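\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\newtheorem*{corollary*}{Corollary}

\newcommand{\defterm}[1]{\textbf{#1}}
\newcommand{\bs}{\backslash}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\gG}{\mathbf{G}}
\newcommand{\gH}{\mathbf{H}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

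\title[A $p$-adic Zilber--Pink theorem]{Galois conjugates of Shimura varieties and a $p$-adic Zilber--Pink theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a quaternionic Shimura variety uniformised by a product of at least two Drinfeld half planes, whose totally real field has no intermediate subfields.
We prove the Zilber--Pink conjecture for subvarieties of $X^n$ in a $p$-adic form, in which Hecke orbits are replaced by uncountable local isogeny classes, as well as in its usual form.
This holds for all $n$ and for all subvarieties up to a dimension governed by the local degree of the reflex field, with bounds that are uniform in the degree.
For suitable $X$ it covers every subvariety of any prescribed power.
We also bound from below the $p$-adic distance to all special subvarieties of large codimension at once.
The proofs apply the Ax--Schanuel theorem to a product of Galois conjugates of $X$, and use neither heights nor point counting.
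\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Unlikely intersections}

Let $V$ be a subvariety of a connected Shimura variety; subvarieties are always closed and irreducible.
For a subvariety $W$, write $d(W)$ for the dimension of the smallest special subvariety containing $W$, and call $d(W)-\dim W$ the \defterm{defect} of $W$.
A subvariety $W\subset V$ is \defterm{optimal} if every strictly larger subvariety of $V$ has strictly larger defect.
The Zilber--Pink conjecture, as formulated in \cite{HP16,DR18}, says that $V$ has only finitely many optimal subvarieties.

Special points and Hecke orbits are dense in the complex topology, so nothing survives of the conjecture if we pass to their closures.
In a $p$-adic topology they can be far from dense, and one can ask for more.

\begin{question}\label{q:local}
Does finiteness persist when special points and Hecke orbits are replaced by their local counterparts at a single prime $p$?
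\end{question}

\begin{question}\label{q:distance}
Away from a proper closed subset, does $V$ keep a positive $p$-adic distance from the union of the special subvarieties of codimension greater than $\dim V$?
\end{question}

We answer both questions for powers of the following Shimura varieties, in a range of dimensions.
Fix a prime $p$ and identify $\bC$ with $\bC_p$ by a field isomorphism.
Let $F$ be a totally real number field whose only subfields are $\bQ$ and $F$.
Let $B$ be a quaternion algebra over $F$ which is split at exactly $r\geq2$ real places $\sigma_1,\dotsc,\sigma_r$.
Each $\sigma_i\colon F\to\bC=\bC_p$ induces a prime $\mathfrak p_i$ of $F$.
We assume that these primes are distinct and that $B$ is ramified at all of them.

Let $F_i$ be the closure of $\sigma_i(F)$ in $\bC_p$.
The compositum $E_p=F_1\dotsm F_r$ is the completion of the reflex field.
Put
\[ m=[E_p:\bQ_p], \qquad \eta=\frac{3}{rm}\sum_{i=1}^r[F_i:\bQ_p]. \]
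We assume throughout that $\eta<1$.
For instance, if $r=2$ and the degrees $f_i=[F_i:\bQ_p]$ are coprime, then $\eta=\frac32(f_1^{-1}+f_2^{-1})$.

Let $X=\Gamma\bs\bH^r$ be a connected component of the Shimura variety of $B^\times$, at a sufficiently small level which is maximal at the $\mathfrak p_i$.
It is a smooth projective variety.
Put
\[ \Omega=\prod_{i=1}^r\bigl(\bP^1_{\bC_p}\smallsetminus\bP^1(F_i)\bigr), \qquad J=\prod_{i=1}^r\PGL_2(F_i). \]
By a theorem of Varshavsky \cite[Thm.~5.3]{Var98}, the rigid space $X^{\an}$ over $\bC_p$ is the quotient of $\Omega$ by a torsion-free cocompact lattice in $J$.
We write $\pi\colon\Omega\to X^{\an}$ for the quotient map, and also for its powers.

\subsection*{Local isogeny classes}

Call two points of $X(\bC_p)$ \defterm{locally isogenous} if their lifts to $\Omega$ lie in the same $J$-orbit.
Call a point \defterm{locally special} if the $i$-th coordinate of a lift is quadratic over $F_i$ for every $i$.
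The names come from Drinfeld's description of $\Omega$ as a moduli space of $p$-divisible groups, which we shall not need.
Points in the same Hecke orbit are locally isogenous, and special points are locally special (Lemma~\ref{lem:hecke}).

Two coordinates are \defterm{linked} on a subvariety $W\subset X^n$ if the corresponding projection of $W$ to $X\times X$ lies in a Hecke correspondence.
This is an equivalence relation.
By Lemma~\ref{lem:ws}, $d(W)$ is $r$ times the number of classes which remain after we discard those whose coordinates are constant with special values.

Define $d_p(W)$ by the same rule with two changes: merge constant classes whose values are locally isogenous, and discard all constant classes whose values are locally special.
Then $\dim W\leq d_p(W)\leq d(W)$.
Using $d_p$ instead of $d$ in the defect gives the notion of a \defterm{$p$-optimal} subvariety.
Fix a projective embedding of $X^n$.
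The main result answers Question~\ref{q:local}.

\begin{theorem}\label{thm:finite}
Let $n\geq1$ and let $V\subset X^n$ be a subvariety over $\bC_p$ such that
\[ (\dim V+1)\,\eta<1. \]
Then $V$ has only finitely many $p$-optimal subvarieties, and only finitely many optimal subvarieties.
Their number and their degrees are bounded in terms of $X^n$ and $\deg V$.
\end{theorem}

For example, suppose that $\eta<1/2$ and that $C\subset X^n$ is a curve with no constant or linked coordinates.
Then only finitely many points of $C(\bC_p)$ have two locally isogenous coordinates.

The constant $\eta$ can be made as small as we like, for any $r\geq2$ (Proposition~\ref{prop:examples}).
So for each $n$ there are Shimura surfaces $X$ for which the theorem applies to \emph{every} subvariety of $X^n$.
For a fixed $X$ some bound on $\dim V$ is necessary, because the $p$-adic statement is false in large dimension (Proposition~\ref{prop:failure}).
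What holds in all dimensions is the predicted inequality between codimensions, up to the factor $1-\eta$.

\begin{theorem}\label{thm:nondense}
Let $d_*$ be either $d_p$ or $d$, and let $V\subset X^n$ be any subvariety.
The union of the subvarieties $W\subsetneq V$ such that
\[ \dim V-\dim W\leq(1-\eta)\bigl(d_*(V)-d_*(W)\bigr) \]
is not Zariski dense in $V$.
\end{theorem}

\subsection*{Distance to special subvarieties}

Let $\operatorname{dist}$ be the $p$-adic projective metric on $X^n(\bC_p)$.
For a homogeneous polynomial $P$, let $\|P(x)\|$ be the absolute value of $P$ on a coordinate vector of $x$ of norm $1$.

\begin{theorem}\label{thm:distance}
Let $V\subset X^n$ be a subvariety which is not contained in a proper weakly special subvariety, and let $c$ be an integer such that $\dim V\leq(1-\eta)c$.
Then there is a homogeneous polynomial $P$, not identically zero on $V$, such that
\[ \operatorname{dist}(x,y)\geq\|P(x)\| \]
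for all $x\in V(\bC_p)$ and all $y\in X^n(\bC_p)$ with $d_p(y)\leq rn-c$.
In particular this holds whenever $y$ lies on a special subvariety of codimension at least $c$.
\end{theorem}

In the range of Theorem~\ref{thm:finite} we can take $c=\dim V+1$, which answers Question~\ref{q:distance}.
Thus $V$ meets even the $p$-adic closure of the union of these special subvarieties in a set which is not Zariski dense.

\subsection*{Relation to earlier work}

Orr \cite{Orr21a} deduced from Langlands's conjecture on conjugation that Galois conjugates of special subvarieties are special.
His purpose was to complete a step in the strategy of Daw and Ren \cite{DR18}, which derives the Zilber--Pink conjecture from lower bounds for Galois orbits and other arithmetic hypotheses.
That approach has given results for curves, among them \cite{HP12,Orr21b,DO25}.
Curves in $Y(1)^3$ and in $\mathcal A_2$ are treated in \cite{Pap26,Ope26a}, and subvarieties not defined over $\overline{\bQ}$ in \cite{ADEF26}.

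A proof of the whole conjecture has very recently been announced by Alp\"oge, and one is claimed in a preprint of OpenAI \cite{Ope26b}, which we know only through its citation in \cite{ADEF26}.
If these are correct, they contain our statements about $d$, for which we then offer a short independent proof.
The main contribution of this paper lies in the statements about $d_p$ and about distance.
They concern uncountable families of points, most of which are Hodge generic, and the Zilber--Pink conjecture says nothing about such points.
Our method gives no result for $Y(1)^n$ or $\mathcal A_g$, and we do not claim that our bounds are effective.

Lower bounds for the $p$-adic distance from special points to a subvariety go back to Tate and Voloch \cite{TV96}; Habegger \cite{Hab14} treated ordinary special points of $Y(1)^n$.
Other $p$-adic approaches to unlikely intersections include \cite{Sca06,Dog25}.
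Chambert-Loir and Loeser \cite{CLL17} proved an Ax--Lindemann theorem for products of Mumford curves.

Our proof uses the automorphisms which do \emph{not} fix the reflex field.
The lift of a special subvariety to $\Omega^n$ is defined by equations with parameters in $\bZ_p$.
Conjugating by $\Gal(\overline{\bQ}_p/\bQ_p)$ gives $m$ systems of equations, on $m$ incommensurable Shimura varieties, all with the same parameters.
When $m$ is large, these systems are together overdetermined.
Playing a large local degree against a small number of parameters is an idea from Chabauty's method over number fields \cite{Sik13} and from the work of Lawrence and Venkatesh \cite{LV20}.
The former was combined with Ax--Schanuel theorems by Dogra \cite{Dog24}.
We obtain uniformity by taking fibre powers, as in \cite{CHM97}.

\subsection*{Outline of paper}

Section~\ref{sec:prelim} describes the conjugates of $X$ and the special subvarieties of their products.
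Section~\ref{sec:ax} puts the Ax--Schanuel theorem into a form which involves only formal power series.
Section~\ref{sec:unif} compares the complex and $p$-adic uniformisations.
Section~\ref{sec:main} contains the central dimension estimate and the proof of Theorem~\ref{thm:distance}.
Theorems~\ref{thm:nondense} and~\ref{thm:finite} are proved in section~\ref{sec:finite}, and section~\ref{sec:examples} gives examples.

\section{Preliminaries: conjugates and special subvarieties}\label{sec:prelim}

Let $\gG=\Res_{F/\bQ}(B^\times/F^\times)$.
A \defterm{Hecke correspondence} on $X$ is the image in $X\times X$ of the graph of an element $q\in\gG(\bQ)^+$ acting on $\bH^r$.
It is the image of $T_q=(\Gamma\cap q^{-1}\Gamma q)\bs\bH^r$ under a pair of finite \'etale maps to $X$.

The group $\Gal(\overline{\bQ}_p/\bQ_p)$ acts on $\bC_p=\bC$ by $p$-adic isometries.
Choose elements $w_1=1,w_2,\dotsc,w_m$ whose restrictions are the $m$ embeddings of $E_p$ over $\bQ_p$, and put $X_j=w_jX$.
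Let $\Sigma=\{\sigma_1,\dotsc,\sigma_r\}$.
The sets $w_j\Sigma$ are pairwise distinct.
Indeed, $w_j\sigma_i$ induces the prime $\mathfrak p_i$, so $w_j\Sigma=w_l\Sigma$ forces $w_j\sigma_i=w_l\sigma_i$ for all $i$, and then $j=l$.

We use the following case of Langlands's conjecture on conjugation, which is a theorem of Borovoi and Milne.
For the identification of the group, see \cite[Thm.~1.3 and its proof]{MS10}.
The last sentence follows from equivariance under the finite adelic group \cite[Thm.~4.2(a)]{Orr21a}.

\begin{theorem}\label{thm:langlands}
Let $B_j$ be the quaternion algebra over $F$ which has the same finite ramification as $B$ and whose set of split real places is $w_j\Sigma$.
Let $\gG_j=\Res_{F/\bQ}(B_j^\times/F^\times)$.
Then $X_j\cong\Gamma_j\bs\bH^r$ for a torsion-free arithmetic subgroup $\Gamma_j\subset\gG_j(\bQ)^+$.
Conjugation by $w_j$ is a bijection between the Hecke correspondences on $X$ and those on $X_j$.
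\end{theorem}

The assumption $\eta<1$ has two consequences.
First, $m>1$, so $\Sigma$ is not the set of all real places.
Second, $F/\bQ$ is not Galois, since otherwise the $F_i$ would coincide and $\eta$ would be $3$.
As $F$ has no intermediate subfields, it therefore has no non-trivial automorphisms.

\begin{lemma}\label{lem:groups}
\begin{enumerate}[(a)]
\item The only connected semisimple $\bQ$-subgroups of $\gG_j$ are $1$ and $\gG_j$.
\item If $\gG_j\to\gG_l$ is a $\bQ$-isomorphism, then $j=l$ and the isomorphism is conjugation by an element of $\gG_j(\bQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\overline{\bQ}$, the group $\gG_j$ is a product of copies of $\PGL_2$ indexed by the embeddings of $F$.
The Galois group permutes the factors primitively.
A non-trivial connected semisimple $\bQ$-subgroup $\gH$ surjects onto one factor, and hence onto each factor.
Call two factors equivalent if the two projections of $\gH$ have the same kernel.
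This relation is Galois stable, so either no two factors are equivalent or all are.
In the first case $\gH=\gG_j$.
In the second case $\gH_\bR$ maps isomorphically onto every factor of $\gG_{j,\bR}$.
This is impossible, because some factors are compact and some are not.

A $\bQ$-isomorphism $\gG_j\to\gG_l$ is given by an automorphism of $F$ and a semilinear isomorphism of the underlying absolutely simple groups.
The automorphism of $F$ is trivial.
Hence $B_j\cong B_l$, so $j=l$, and the isomorphism is inner by the Skolem--Noether theorem.
\end{proof}

\begin{lemma}\label{lem:ws}
\begin{enumerate}[(a)]
\item Let $Y\subset X_1^n\times\dotsb\times X_m^n$ be a subvariety which lies in a proper weakly special subvariety.
Then some coordinate is constant on $Y$, or two coordinates in the same block $X_j^n$ are linked on $Y$.
\item For a subvariety $W\subset X^n$, the number $d(W)/r$ is the number of classes of linked coordinates on $W$, other than those which are constant with special values.
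\end{enumerate}
\end{lemma}

\begin{proof}
A weakly special subvariety is the image of an orbit $\gH(\bR)^+h$.
Here $h$ is a point of the symmetric domain, regarded as a homomorphism from the Deligne torus, and $\gH$ is a connected semisimple $\bQ$-subgroup normalised by $h$.
For a special subvariety we can take $h$ to lie above a special point \cite[\S4]{Moo98}.

By Lemma~\ref{lem:groups} and Goursat's lemma, $\gH$ is trivial in some coordinates, and on the others it is a product of diagonal subgroups twisted by rational inner automorphisms.
Each diagonal involves only one $\gG_j$.
Such a diagonal is its own normaliser.
So if it relates the coordinates $a$ and $b$ through $q\in\gG_j(\bQ)$, then $h_b=qh_aq^{-1}$.
In particular $q$ preserves $\bH^r$, so $q\in\gG_j(\bQ)^+$.

The orbit is therefore defined by equations of the forms $\tau_b=q\tau_a$ and $\tau_b=h_b$.
This proves (a).
It also shows that the special subvarieties of $X^n$ are the images of the sets defined by such equations with the constants $h_b$ lying above special points, which gives (b).
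\end{proof}

\section{The Ax--Schanuel theorem}\label{sec:ax}

Let $S$ be a product of copies of the $X_j$, let $N=\dim S$, and let $\mathcal G\subset\bH^N\times S$ be the graph of the complex uniformisation.
The following is a case of the theorem of Mok, Pila and Tsimerman \cite[Thm.~1.1]{MPT19}.

\begin{theorem}\label{thm:mpt}
Let $R\subset\mathbb A^N\times S$ be an algebraic subvariety and let $\mathcal U$ be an irreducible analytic component of $R\cap\mathcal G$.
If $\dim R<N+\dim\mathcal U$, then the image of $\mathcal U$ in $S$ lies in a proper weakly special subvariety.
\end{theorem}

We need a version which does not refer to the topology of $\bC$.

\begin{lemma}\label{lem:formal}
Let $x\colon\Spec\bC[[t_1,\dotsc,t_a]]\to S$ be a $\bC$-morphism whose image lies in no proper weakly special subvariety.
Choose a lift of $x(0)$ to $\bH^N$, and let $\tau\in\bC[[t]]^N$ be the pullback of the resulting local coordinates on $S$.
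Let $\theta$ be a finite tuple in $\bC[[t]]$ such that the Jacobian matrix of $(\tau,\theta)$ has rank $a$.
Then
\[ \trdeg_\bC\bC(x,\tau,\theta)\geq N+a. \]
\end{lemma}

\begin{proof}
Let $\rho$ be the rank of the Jacobian matrix of $\tau$.
Substituting $\tau$ defines a homomorphism to $\bC[[t]]$ from the ring of holomorphic germs on $\mathcal G\cong\bH^N$ at $\tau(0)$.
Its kernel $\mathfrak q$ is prime, and so defines an irreducible analytic germ, say of dimension $\rho'$.
This germ is generically smooth, so the Jacobian matrix of a set of generators of $\mathfrak q$ has rank $N-\rho'$ modulo $\mathfrak q$.
By the chain rule, $\rho\leq\rho'$.

Let $R$ be the Zariski closure of $(\tau,x)$.
The germ lies in a component $\mathcal U$ of $R\cap\mathcal G$.
Any subvariety of $S$ which contains the image of $\mathcal U$ contains the image of $x$.
Theorem~\ref{thm:mpt} therefore gives
\[ \trdeg_\bC\bC(x,\tau)=\dim R\geq N+\rho. \]
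The differential of any element of $\bC(x,\tau)$ lies in the span of the differentials of the entries of $\tau$.
We can choose $a-\rho$ entries of $\theta$ whose differentials are linearly independent modulo this span.
These entries are algebraically independent over $\bC(x,\tau)$.
\end{proof}

\section{The two uniformisations}\label{sec:unif}

Conjugating $\pi$ by $w_j$ gives a uniformisation $\pi_j\colon w_j\Omega\to X_j^{\an}$ which satisfies
\[ \pi_j(w_jz)=w_j\pi(z). \]
Here $w_j\Omega$ is the product of the Drinfeld half planes of the fields $w_jF_i$.

Let $x$ be a closed point of $X_j$.
The completed local ring $\widehat{\mathcal O}_x$ is the same for the algebraic variety, the complex manifold and the rigid space.
A lift of $x$ to $\bH^r$ gives coordinates $\tau_1,\dotsc,\tau_r\in\widehat{\mathcal O}_x$, and a lift to $w_j\Omega$ gives coordinates $z_1,\dotsc,z_r\in\widehat{\mathcal O}_x$.
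The next lemma can be extracted from the comparison of standard principal bundles in \cite{Var98}.
We include a direct proof.

\begin{lemma}\label{lem:compare}
After a renumbering of the $\tau_i$ which does not depend on $x$, each $z_i$ is the image of $\tau_i$ under an element of $\PGL_2(\bC)$.
\end{lemma}

\begin{proof}
The forms $d\tau_i$ span line bundles $L_i$, and the forms $dz_i$ span line bundles $L_i'$.
These are algebraic by complex and rigid GAGA, and the cotangent bundle of $X_j$ is $\bigoplus L_i=\bigoplus L_i'$.
We claim that
\begin{equation}\label{eq:vanish}
\Hom(L_l,L_i)=0\quad(l\neq i), \qquad H^0(X_j,L_i^{\otimes2})=0.
\end{equation}

Write $y_i=\operatorname{Im}\tau_i$.
A non-zero homomorphism $d\tau_l\mapsto f\,d\tau_i$ gives a $\Gamma_j$-invariant function $|f|y_i/y_l$, which attains a positive maximum because $X_j$ is compact.
Near the maximum its logarithm is strictly subharmonic in $\tau_l$, which is absurd.

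Similarly, a section $f\,d\tau_i^2$ gives an invariant function $|f|y_i^2$, which attains its maximum at some point $\tau^0$.
By the maximum principle, $f$ is constant on the slice $\tau_i=\tau_i^0$.
Since $r\geq2$, the irreducible lattice $\Gamma_j$ has dense image in each factor $\mathrm{PSL}_2(\bR)$, so the translates of this slice are dense in $\bH^r$.
Hence $|f|y_i^2$ is constant.
As $\log y_i$ is not harmonic, $f=0$.
This proves \eqref{eq:vanish}.

By \eqref{eq:vanish}, the endomorphism algebra of the cotangent bundle is $\bC^r$, acting diagonally on $\bigoplus L_i$.
The projectors onto the $L_i'$ belong to this algebra, so $L_i'=L_i$ after renumbering.
Thus $z_i$ is a power series in $\tau_i-\tau_i(x)$ alone.

Let $\partial$ be a local generator of the summand $L_i^\vee$ of the tangent bundle, and put
\[ \mathcal S_\partial(u)=\frac{\partial^3u}{\partial u}-\frac32\Bigl(\frac{\partial^2u}{\partial u}\Bigr)^2. \]
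This is invariant under M\"obius transformations of $u$, and for a unit $f$ we have
\[ \mathcal S_{f\partial}(u)=f^2\mathcal S_\partial(u)+f\,\partial^2f-\tfrac12(\partial f)^2. \]
This transformation rule defines an algebraic torsor under $L_i^{\otimes2}$ on $X_j$.
The functions $\mathcal S_\partial(\tau_i)$ form a global holomorphic section of the torsor, and the functions $\mathcal S_\partial(z_i)$ form a global rigid analytic section.
A section of the torsor is a splitting of an extension of coherent sheaves, so both sections are algebraic by GAGA.
By \eqref{eq:vanish} they are equal.
In $\widehat{\mathcal O}_x$, their difference is $(\partial\tau_i)^2$ times the Schwarzian derivative of $z_i$ with respect to $\tau_i$.
So this Schwarzian derivative vanishes, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:hecke}
\begin{enumerate}[(a)]
\item Let $T$ be a Hecke correspondence on $X$.
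The intersection of $\pi^{-1}(T)$ with any affinoid domain in $\Omega^2$ lies in a finite union of graphs of elements of $J$.
\item Every special point of $X$ is locally special.
\item The lifts of the locally special points form finitely many $J$-orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the image of $T_q$, and let $\widetilde T$ be the fibre product of $T_q^{\an}$ and $\Omega^2$ over $(X^2)^{\an}$.
Each of the two projections $z,z'\colon\widetilde T\to\Omega$ is the composite of a covering map, namely a base change of $\pi$, and a finite \'etale map.
Since $\Omega$ is connected, both projections are surjective on each connected component $C$ of $\widetilde T$.

At a point of $C$, the two systems of complex coordinates are related by $q$.
So by Lemma~\ref{lem:compare} we have $z'=gz$ in the completed local ring, for some $g\in\PGL_2(\bC_p)^r$.
As $C$ is smooth and connected, $z'=gz$ on all of $C$.
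By surjectivity, $g\Omega=\Omega$.
Hence $g_i$ preserves $\bP^1(F_i)$ for each $i$, and $g\in J$.
The map $\widetilde T\to\Omega^2$ is finite, so only finitely many components meet the preimage of a given affinoid domain.
This proves (a).

Let $x$ be a special point.
A lift of $x$ to $\bH^r$ is fixed by $K^\times$ for some CM quadratic extension $K\subset B$ of $F$.
Take $q\in K\smallsetminus F$.
Then $T_q$ has a point above $(x,x)$, at which the two projections induce an automorphism of the tangent space at $x$.
The eigenvalues of this automorphism are conjugates of $q/\bar q$, so none of them is $1$.
Given a lift $z\in\Omega$ of $x$, the proof of (a) provides $g\in J$ which fixes $z$ and whose derivative at $z$ has these eigenvalues.
Thus $z_i$ is a fixed point of a non-trivial element of $\PGL_2(F_i)$, which proves (b).

Finally, $F_i$ has finitely many quadratic extensions $F_i'$, and the affine group of $F_i$ acts transitively on each set $F_i'\smallsetminus F_i$.
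\end{proof}

\section{Conjugation of local relations}\label{sec:main}

In this section $V\subset X^n$ is a subvariety of dimension $e$ with no constant coordinates and no linked pairs of coordinates.
In particular $e\geq1$.
Put $V_j=w_jV\subset X_j^n$.
We write a point of $\Omega^n$ as $z=(z_1,\dotsc,z_n)$, where now $z_b=(z_{b,1},\dotsc,z_{b,r})\in\Omega$.

Since $X$ is projective and $\pi$ is a covering map, there are finitely many affinoid domains $U\subset\Omega^n$ which $\pi$ maps isomorphically onto affinoid domains covering $(X^n)^{\an}$.
We choose them so that, on each $\pi(U)$, one fixed homogeneous coordinate has the largest absolute value.
We call these $U$ \defterm{charts}.

We shall study systems of relations
\begin{equation}\label{eq:relations}
z_b=g_b\,z_{s(b)} \qquad (b\in I,\ g_b\in J).
\end{equation}
Here $I$ is a subset of $\{1,\dotsc,n\}$.
The \defterm{source} $s(b)$ is either an index outside $I$ or a point of $\Omega(\bC_p)$; in the second case $z_{s(b)}$ means that point.
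The component $g_{b,i}$ can be represented by a matrix with entries in $\mathcal O_{F_i}$, one of which is $1$.
A \defterm{pattern} consists of the set $I$, the sources, and the position of this entry for each $(b,i)$.
There are finitely many patterns whose point sources lie in a given finite set.

Fix a pattern and put $k=|I|$.
Expand the other three entries of each matrix in a fixed $\bZ_p$-basis of $\mathcal O_{F_i}$.
This encodes $(g_b)$ as a vector $\theta\in\bZ_p^\ell$, where
\[ \ell=3k\sum_i[F_i:\bQ_p]=\eta mrk. \]
The relations \eqref{eq:relations} become polynomial equations
\[ \Phi_{b,i}(\theta,z):=(\gamma u+\delta)z_{b,i}-(\alpha u+\beta)=0, \qquad u=z_{s(b),i}, \]
in which the entries $\alpha,\beta,\gamma,\delta$ of $g_{b,i}$ are affine-linear functions of $\theta$.
We call $\gamma u+\delta$ the \defterm{denominator} of the equation.

We now let $\theta$ vary in the closed unit polydisc $\bD^\ell$ over $\bC_p$.
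Given a chart $U$, form the affinoid space
\[ \mathcal Y=\bD^\ell\times\prod_{j=1}^m\bigl(w_jU\cap\pi_j^{-1}(V_j)\bigr), \]
with coordinates $(\theta,z^{(1)},\dotsc,z^{(m)})$.
Let $A\subset\mathcal Y$ be the closed analytic subset defined by the equations
\[ (w_j\Phi_{b,i})(\theta,z^{(j)})=0 \quad\text{for all } j,b,i, \]
where $w_j$ acts on coefficients.
Let $\Delta$ be the product of the denominators of all these equations, and let $x^{(j)}=\pi_j(z^{(j)})\colon\mathcal Y\to V_j^{\an}$.

Two properties of $A$ are essential.
First, it is affinoid, so it has finitely many irreducible components.
Second, each $w_j$ fixes $\bZ_p$, so
\begin{equation}\label{eq:conjugate}
(w_j\Phi_{b,i})(\theta,w_jz)=w_j\bigl(\Phi_{b,i}(\theta,z)\bigr) \qquad\text{for }\theta\in\bZ_p^\ell,
\end{equation}
and similarly for the denominators.

\begin{proposition}\label{prop:dimension}
Let $A_0$ be an irreducible component of $A$ on which $\Delta$ does not vanish identically.
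Suppose that $x^{(j)}(A_0)$ is Zariski dense in $V_j$ for every $j$.
Then
\[ \dim A_0\leq m\bigl(e-(1-\eta)rk\bigr). \]
\end{proposition}

\begin{proof}
Let $Y$ be the Zariski closure of the image of $A_0$ in $S=X_1^n\times\dotsb\times X_m^n$.
It is irreducible and surjects onto each $V_j$.
By Theorem~\ref{thm:langlands}, no $V_j$ has constant or linked coordinates.
So by Lemma~\ref{lem:ws}(a), $Y$ lies in no proper weakly special subvariety of $S$.

Give $A_0$ its reduced structure and let $a=\dim A_0$.
Completing at a smooth point embeds the integral domain $\mathcal O(A_0)$ into $\bC[[t_1,\dotsc,t_a]]$.
We obtain a morphism $x\colon\Spec\bC[[t]]\to S$ whose image is Zariski dense in $Y$.
The functions $\theta$ and $z=(z^{(1)},\dotsc,z^{(m)})$ define an immersion of $A_0$, so their Jacobian matrix has rank $a$.
By Lemma~\ref{lem:compare}, the entries of $z$ are M\"obius transforms, with constant coefficients, of the complex coordinates $\tau$ along $x$.
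Lemma~\ref{lem:formal} therefore gives
\[ \trdeg_\bC\bC(x,z,\theta)\geq mrn+a. \]

On the other hand, $\theta$ contributes at most $\ell$ to this transcendence degree, and $x$ contributes at most $me$.
Since $\Delta\neq0$, each $z_b^{(j)}$ with $b\in I$ is a rational function of $\theta$ and of the coordinates of $z^{(j)}$ with index outside $I$.
Hence
\[ \trdeg_\bC\bC(x,z,\theta)\leq\ell+me+mr(n-k). \]
Comparing the two bounds and substituting $\ell=\eta mrk$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Since $V$ lies in no proper weakly special subvariety, it has no constant or linked coordinates.
By Lemma~\ref{lem:hecke}(c), we can choose a finite set $Q\subset\Omega(\bC_p)$ which represents the $J$-orbits of lifts of locally special points.
Consider all charts, and all patterns with point sources in $Q$ and $rk\geq c$.
This gives finitely many spaces $A$.

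Let $A_0$ be a component of one of them on which $\Delta\neq0$.
If $x^{(j)}(A_0)$ were Zariski dense in $V_j$ for every $j$, then $\dim A_0$ would be positive, whereas Proposition~\ref{prop:dimension} would give $\dim A_0\leq0$.
So there are an index $j$ and a homogeneous polynomial $P_0$, not identically zero on $V$, such that $w_jP_0$ vanishes on $x^{(j)}(A_0)$.
Let $P_1$ be the product of these finitely many polynomials.
On each chart, we dehomogenise $P_1$ by the largest coordinate.
For each $A$, the function
\[ \Psi=\Delta\cdot\prod_{j=1}^m(w_jP_1)(x^{(j)}) \]
vanishes on $A$.
By the Nullstellensatz for affinoid algebras, a power of $\Psi$ lies in the ideal of $\mathcal O(\mathcal Y)$ generated by the $w_j\Phi_{b,i}$.
Functions on $\mathcal Y$ are bounded, so there is an integer $\kappa\geq1$ such that
\begin{equation}\label{eq:null}
|\Psi|^\kappa\ll\max_{j,b,i}|w_j\Phi_{b,i}| \quad\text{on each }\mathcal Y.
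\end{equation}
Here and below, implied constants do not depend on the points considered.

Now take $x$ and $y$ as in the theorem, and write $x=\pi(z)$ with $z$ in a chart $U$.
An affinoid domain is a finite union of rational domains, and analytic functions on it are Lipschitz.
Hence there is a constant $\epsilon>0$ such that, if $\operatorname{dist}(x,y)<\epsilon$, then $y=\pi(z')$ with $z'\in U$ and $|z-z'|\ll\operatorname{dist}(x,y)$.

Choose one coordinate from each of the classes counted by $d_p(y)$, and let $I$ consist of the remaining coordinates.
Then $r|I|\geq c$, and $z'$ satisfies a system \eqref{eq:relations} for one of our patterns and some $\theta\in\bZ_p^\ell$.
Thus
\[ |\Phi_{b,i}(\theta,z)|\ll\operatorname{dist}(x,y). \]
The coordinates $u$ of $z'$ and of the points of $Q$ are bounded, and bounded away from $F_i$.
Since one matrix entry is $1$, it follows that $\max(|\alpha u+\beta|,|\gamma u+\delta|)\gg1$.
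As $\Phi_{b,i}(\theta,z')=0$ and $z'$ is bounded, we get $|\gamma u+\delta|\gg1$.
After decreasing $\epsilon$, the denominators at $z$ satisfy the same bound.

Evaluate \eqref{eq:null} at $(\theta,w_1z,\dotsc,w_mz)\in\mathcal Y$.
By \eqref{eq:conjugate}, and because the $w_j$ are isometries, we obtain
\[ \|P_1(x)\|^{m\kappa}\ll\operatorname{dist}(x,y). \]
This is trivially true also when $\operatorname{dist}(x,y)\geq\epsilon$.
So we can take $P$ to be a small non-zero multiple of $P_1^{m\kappa}$.
The last sentence of the theorem follows from $d_p(y)\leq d(y)$.
\end{proof}

\section{Conjugation and finiteness}\label{sec:finite}

We treat $d_*=d$ and $d_*=d_p$ together.
By the \defterm{classes} of a subvariety $W$ we mean the classes of coordinates used to define $d_*(W)$, and we call the discarded ones \defterm{trivial}.
On passing to a smaller subvariety, classes can only merge, and trivial classes stay trivial.
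So $d_*$ is monotone under inclusion.

\begin{proof}[Proof of Theorem~\ref{thm:nondense}]
We may assume that $e=\dim V$ is positive.
Choose one coordinate from each non-constant class of $V$, and number these $1,\dotsc,n'$.
The projection of $V$ onto its image $V'\subset X^{n'}$ is finite, and $V'$ has no constant or linked coordinates.
We apply section~\ref{sec:main} to $V'$.
Let $Q\subset\Omega(\bC_p)$ be a finite set which contains a lift of each constant coordinate of $V$, and which meets every $J$-orbit of lifts of locally special points.

Let $W$ be as in the theorem, let $W'$ be its image in $V'$, and write $d_*(V)-d_*(W)=rk$.
The non-trivial constant classes of $V$ remain distinct and non-trivial on $W$.
So $W$ has exactly $n'-k$ further non-trivial classes, and each of these contains an index in $\{1,\dotsc,n'\}$.
Choose one such index from each, and let $I$ be the set of the other $k$ indices in $\{1,\dotsc,n'\}$.
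Each $b\in I$ is either in the class of a chosen index, or else is constant on $W$ with lifts in $JQ$, by Lemma~\ref{lem:hecke}.

Choose a smooth point of $W'$ and a lift of it in some chart $U$.
This lift has a neighbourhood $\widetilde W$ in $U\cap\pi^{-1}(W')$ which is a closed polydisc of dimension $\dim W$.
Note that $\pi(\widetilde W)$ is Zariski dense in $W'$.
A single system of relations \eqref{eq:relations}, with point sources in $Q$, holds on all of $\widetilde W$.
For constant coordinates this is clear.
For linked coordinates it follows from Lemma~\ref{lem:hecke}(a), because $\widetilde W$ is irreducible.

Let $\theta\in\bZ_p^\ell$ be the parameter of this system, and let $A$ be the space attached to its pattern and to $U$.
By \eqref{eq:conjugate}, $A$ contains the polydisc
\[ A_W=\{\theta\}\times w_1\widetilde W\times\dotsb\times w_m\widetilde W. \]
The function $\Delta$ has no zeros on $A_W$, because $(\gamma,\delta)$ is a non-zero vector in $F_i^2$ and $u\notin F_i$.
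Choose an irreducible component $A_0$ of $A$ which contains $A_W$.

Suppose that the union of the $W$ is Zariski dense in $V$.
There are only finitely many possibilities for the pattern, the chart and the component $A_0$.
So some family of $W$ which share these data already has Zariski dense union.
The Zariski closure of $x^{(j)}(A_0)$ contains $w_jW'$ for every $W$ in this family, and is therefore equal to $w_jV'$.
Thus Proposition~\ref{prop:dimension} applies to $A_0$.

Take any $W$ in the family.
Since $W'\neq V'$, the condition $x^{(1)}\in W'$ defines a proper closed subset of $A_0$, and this subset contains $A_W$.
Hence
\[ m\dim W=\dim A_W<\dim A_0\leq m\bigl(e-(1-\eta)rk\bigr). \]
So $e-\dim W>(1-\eta)rk$, contrary to the choice of $W$.
\end{proof}

Call a subvariety $W\subset V$ \defterm{atypical} if its defect is smaller than that of $V$, that is, if
\begin{equation}\label{eq:atypical}
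d_*(V)-d_*(W)\geq\dim V-\dim W+1.
\end{equation}
Theorem~\ref{thm:nondense} has no restriction on dimension, so we can apply it to fibre powers of families.
This yields the following uniform statement.

\begin{proposition}\label{prop:uniform}
Suppose that $(e+1)\eta<1$.
For all $n$ and $D$, there is an integer $D'$ with the following property.
If $V\subset X^n$ is a subvariety of dimension $e$ and degree at most $D$, then all atypical subvarieties of $V$ lie in one hypersurface of degree at most $D'$ which does not contain $V$.
\end{proposition}

\begin{proof}
Suppose not.
Then there is a sequence of such subvarieties $V_\nu$, with the following property: if $N_\nu$ is the union of the atypical subvarieties of $V_\nu$, then every homogeneous polynomial of degree at most $\nu$ which vanishes on $N_\nu$ vanishes on $V_\nu$.
The $V_\nu$ are parametrised by points of a Chow variety of some finite dimension $t$.
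Choose $M\geq1$ such that
\[ M\bigl(1-(e+1)\eta\bigr)\geq t. \]

Let $Y\subset X^{nM}$ be the Zariski closure of $\bigcup_\nu V_\nu^M$.
Then $\dim Y\leq Me+t$.
Pass to a subsequence for which $Y$ is minimal.
Then every further subsequence gives the same $Y$, and so $Y$ is irreducible.
A multihomogeneous polynomial of degree at most $\nu$ in each of the $M$ factors which vanishes on $N_\nu^M$ also vanishes on $V_\nu^M$, as we see by treating one factor at a time.
Hence $\bigcup_\nu N_\nu^M$ is Zariski dense in $Y$.

The set $N_\nu^M$ is a union of products $W=W_1\times\dotsb\times W_M$ of atypical subvarieties of $V_\nu$.
Let $d_0$ be the contribution of the constant classes to $d_*(V_\nu)$.
These classes are shared by the $M$ factors, whereas non-constant coordinates in different factors are never linked.
Therefore
\[ d_*(V_\nu^M)=d_0+M\bigl(d_*(V_\nu)-d_0\bigr), \qquad d_*(W)\leq d_0+\sum_{i=1}^M\bigl(d_*(W_i)-d_0\bigr). \]
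Put $v=Me-\dim W$, so that $v\leq Me$.
By monotonicity and \eqref{eq:atypical}, we have $d_*(Y)-d_*(W)\geq v+M$.
It follows that
\[ (1-\eta)\bigl(d_*(Y)-d_*(W)\bigr)\geq v+M\bigl(1-(e+1)\eta\bigr)\geq v+t\geq\dim Y-\dim W. \]
Each $W$ is a proper subvariety of $Y$, so this contradicts Theorem~\ref{thm:nondense}.
\end{proof}

\begin{corollary*}[Theorem~\ref{thm:finite}]
If $V\subset X^n$ satisfies $(\dim V+1)\eta<1$, then the number and the degrees of its optimal and $p$-optimal subvarieties are bounded in terms of $X^n$ and $\deg V$.
\end{corollary*}

\begin{proof}
We use induction on $e=\dim V$, the case $e=0$ being trivial.
Let $D=\deg V$, and let $W\subsetneq V$ be optimal with respect to $d_*$.
Then $W$ is atypical, so it lies in a component $V''$ of the intersection of $V$ with the hypersurface of Proposition~\ref{prop:uniform}.
By definition, $W$ is also optimal in $V''$.
By B\'ezout's theorem there are at most $DD'$ components $V''$, each of dimension $e-1$ and degree at most $DD'$.
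The induction hypothesis applies to each of them.
\end{proof}

\section{Examples}\label{sec:examples}

We first show that $\eta$ is small for any totally real field of large degree with full Galois group, provided that the discriminant of $B$ is sufficiently divisible.
Such fields exist in every degree \cite[\S2]{MS10}.

\begin{proposition}\label{prop:examples}
Let $e\geq1$ and $r\geq2$.
Let $F$ be a totally real field of degree at least $6e+r+5$, whose Galois closure has the full symmetric group as its Galois group.
Let $\Sigma$ be any set of $r$ real places of $F$.
Then there are a prime $p$ and an isomorphism $\bC\cong\bC_p$ for which the primes $\mathfrak p_1,\dotsc,\mathfrak p_r$ are distinct and $(e+1)\eta<1$.
\end{proposition}

\begin{proof}
Put $f=3e+3$.
There is a permutation of the embeddings of $F$ which has a cycle of length $f$ through $\sigma_1$, has a cycle of length $f+1$ through $\sigma_2$, and fixes $\sigma_3,\dotsc,\sigma_r$.
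By Chebotarev's theorem, it is the Frobenius element at an unramified prime of the Galois closure.
Choose an isomorphism $\bC\cong\bC_p$ which induces this prime.
The $\mathfrak p_i$ are distinct, because the $\sigma_i$ lie in distinct cycles.
Finally $m=f(f+1)$, so
\[ \eta=\frac{3(2f+r-1)}{rf(f+1)}<\frac3f=\frac1{e+1}. \qedhere \]
\end{proof}

Theorem~\ref{thm:finite} then applies in dimensions up to $e$, for every $B$ which is ramified at the $\mathfrak p_i$ and whose set of split real places is $\Sigma$.
Taking $e=rn$ covers all subvarieties of $X^n$.

Finally we show that, for a fixed $X$, Question~\ref{q:local} has a negative answer in large dimension.

\begin{proposition}\label{prop:failure}
For every $X$ and all sufficiently large $n$, some subvariety of $X^n$ has infinitely many $p$-optimal subvarieties.
\end{proposition}

\begin{proof}
Let $\zeta\in\Omega(\bC_p)$ be a lift of a locally special point.
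By \cite[Lemma~2.9]{Var98}, $X$ has a model over a finite extension $L$ of $\bQ_p$ such that $\pi$ and $\zeta$ are defined over $L$.
For $t\in\bZ_p$, the point $\xi(t)=\pi(\zeta_1+t,\dotsc,\zeta_r+t)\in X(L)$ is locally special.
Choose a non-constant rational function $\varphi$ on $X$, defined over $L$ and regular at $\xi(0)$.

Let $n>[L:\bQ_p]$.
The $\bQ_p$-analytic map
\[ (t_1,\dotsc,t_n)\mapsto\sum_{b=1}^n\varphi(\xi(t_b))\in L \]
has constant rank, less than $n$, on some non-empty open subset of $\bZ_p^n$.
Hecke orbits are countable, so this subset contains a point $t^0$ for which the $\xi(t_b^0)$ lie in distinct Hecke orbits.
The fibre through $t^0$ contains a non-constant arc through $t^0$, given by convergent power series.
Let $V$ be the Zariski closure of the image of this arc in $X^n$.
It is irreducible, it has no linked coordinates, and its constant coordinates are locally special.

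Thus $d_p(V)=rn'$, where $n'\geq1$ is the number of non-constant coordinates.
Since $\sum_b\varphi(x_b)$ is constant on $V$, we have $\dim V<rn'$.
So the defect of $V$ with respect to $d_p$ is positive.
Each point of the arc has defect $0$, and therefore lies in a $p$-optimal subvariety of defect $0$.
These are proper subvarieties of $V$ with Zariski dense union, so there are infinitely many of them.
\end{proof}

\end{document}
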